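\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{prop}[fed]{\textbf{Proposition}}
\newtheorem{conj}[fed]{\textbf{Conjecture}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pinwheels and Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we disprove Rabinowitz' minimal period conjecture for superquadratic Hamiltonians on $\R^{2n}$, for every $n\geq 3$. Any finite set of minimal periods can be removed by a $C^0$-small perturbation which keeps the energy levels star-shaped. There are also real analytic, $C^2$-stable counterexamples which miss a whole interval of minimal periods.
\end{abstract}

\maketitle

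\section{Introduction}

Rabinowitz' article \cite{Rab} of 1978 contains two existence theorems for autonomous Hamiltonian systems. One concerns orbits of prescribed energy and led to the Weinstein conjecture. The other concerns orbits of prescribed period: a superquadratic Hamiltonian on $\R^{2n}$ has a nonconstant $T$-periodic orbit for every $T>0$. The variational method does not tell whether this orbit is simple or is a shorter orbit traversed several times. Rabinowitz conjectured that there is always one whose \emph{minimal} period is $T$. In other words, the action functional should have a critical point on which the rotation of loops acts freely. Our starting point is the work of Albers and Frauenfelder \cite{AF} on the fixed period problem, where the rotation by half a period is used to arrange solutions in pairs. We ask whether such a pair can be pushed into the fixed point set of the rotation.

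The conjecture has produced a large literature, see \cite[Chapter 13]{Long} for an account. After work of Clarke--Ekeland \cite{CE} and Ambrosetti--Mancini \cite{AM} it was proved by Ekeland and Hofer \cite{EH} for Hamiltonians whose Hessian is positive definite away from the origin. Girardi and Matzeu \cite{GM} treated Hamiltonians satisfying pinching conditions. Index iteration theory allows one to weaken the positivity of the Hessian, or to bound the multiplicity of a $T$-periodic orbit in terms of the dimension under weaker assumptions of this type, see \cite{DL,Long}. To our knowledge the conjecture has remained open under its original hypotheses.

We show that it is false for every $n\geq 3$, even for smooth Hamiltonians whose only critical point is the origin and whose energy levels are all star-shaped. Any finite set of minimal periods can be removed by a $C^0$-small perturbation. In particular there are counterexamples arbitrarily close to $|z|^4$, and for each $N$ there is one all of whose $T$-periodic orbits are more than $N$-fold covered. The failure is not caused by degeneracy or by lack of regularity: there is a $C^2$-open set of Hamiltonians, containing real analytic superquadratic ones, which miss an interval of minimal periods. The precise statements are Theorems~\ref{main} and~\ref{stable}.

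The proof attaches to a simple orbit an isotropic \textbf{pinwheel}. This is a cylinder whose second boundary component is wrapped $k$ times around a circle; for $k=2$ it is a M\"obius band. We change the Hamiltonian in a thin neighborhood of the pinwheel so that the orbit slides along it and becomes a $k$-fold cover of the core. The main point is to do this without creating any other orbit of the same period.

Several ingredients have precedents. Orbits which run into a multiple cover appear in Meyer's list of generic bifurcations \cite{Mey} and in the continuation theory of Mallet-Paret and Yorke \cite{MY}. Merging critical points along arcs goes back to Takens \cite{Tak}, and creating a closed orbit inside a flow box to Wilson \cite{Wil}. Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} used the flexibility of curves in symplectic manifolds to merge fixed points in the $C^0$ category. For Lagrangian pinwheels we refer to \cite{ES}. The recent smooth counterexamples to the degenerate Arnold conjecture, see for instance \cite{OAI,Jiao}, exhibit a related flexibility of the fixed period problem on closed manifolds. We do not use them.

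Our method says nothing about $n=2$, nor about the variant of the conjecture for second order systems $\ddot q+\nabla V(q)=0$.

\section{From simple orbits to pinwheels}

We equip $\R^{2n}$ with $\omega=\sum dx_j\wedge dy_j$ and define $X_H$ by $dH=\omega(X_H,\cdot)$. The one-form $\lambda_z=\omega(\cdot,z)$ satisfies
$$d\lambda=-2\omega,\qquad \lambda(X_H)=\langle z,\nabla H(z)\rangle .$$
By an \emph{orbit} we always mean a nonconstant periodic orbit of $X_H$, regarded as an embedded circle. It is \emph{$T$-periodic} if $T$ is an integer multiple of its minimal period.

\begin{conj}[Rabinowitz]\label{rab}
Assume that $H\in C^1(\R^{2n})$ is nonnegative, that $H(z)=o(|z|^2)$ as $z\to0$, and that there is $\mu>2$ such that $0<\mu H(z)\leq\langle z,\nabla H(z)\rangle$ for all large $|z|$. Then for every $T>0$ there is an orbit of minimal period $T$.
\end{conj}

From now on we fix $\mu>2$ and work in a smaller class.

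\begin{fed}
A function $H\in C^\infty(\R^{2n})$ is \emph{admissible} if
$$0<\mu H(z)<\langle z,\nabla H(z)\rangle\qquad\text{for all }z\neq0 .$$
\end{fed}

For admissible $H$ the quotient $H(z)/|z|^\mu$ increases along rays. Hence $H$ is proper and satisfies the hypotheses of Conjecture~\ref{rab}. Its positive levels are star-shaped spheres on which $\lambda$ is a contact form. Spaces of functions on $\R^{2n}$ are given the strong (Whitney) topologies.

\begin{thm}\label{main}
Assume that $n\geq3$ and that $P\subset(0,\infty)$ is finite. Then the admissible Hamiltonians which have no orbit with minimal period in $P$ are $C^0$-dense among all admissible Hamiltonians.
\end{thm}

The choice $P=\{T\}$ disproves Conjecture~\ref{rab}. For $P=\{T,T/2,\dots,T/N\}$ all $T$-periodic orbits are more than $N$-fold covered.

\begin{thm}\label{stable}
Assume that $n\geq3$ and $T>0$.
\begin{description}
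\item[(i)] A $C^0$-dense set of admissible Hamiltonians have a $C^2$-neighborhood in which no Hamiltonian has an orbit of minimal period $T$.
\item[(ii)] There are an interval $I$ containing $T$ in its interior and a real analytic admissible Hamiltonian with a $C^2$-neighborhood in which no Hamiltonian has an orbit with minimal period in $I$.
\end{description}
\end{thm}

Given a nonempty finite set $P$ we abbreviate
$$L=\max P,\qquad \Pi=\{T/m:\ T\in P,\ m\in\mathbb{N}\}.$$
The set $\Pi$ is closed and discrete in $(0,\infty)$. We call an orbit \emph{marked} if its minimal period lies in $\Pi$. A marked orbit is \emph{isolated} if it has a neighborhood which contains no other marked orbit.

The Arzel\`a--Ascoli theorem gives the following \emph{compactness property}. If $H_j\to H$ in $C^1$ near a compact set on which $X_H\neq 0$, then any sequence of marked orbits of $H_j$ in this set has a subsequence converging to a cover of a marked orbit of $H$. We also need Yorke's estimate \cite{Yor}.

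\begin{lemma}\label{yorke}
A $\tau$-periodic solution of $\dot w=X(w)$ in a Euclidean space along which $\|dX\|<2\pi/\tau$ is constant.
\end{lemma}

Indeed, $\dot w$ has mean zero and $\ddot w=dX(w)\dot w$, so $\dot w=0$ by Wirtinger's inequality. Since the Hessian of an admissible Hamiltonian vanishes at the origin, no marked orbit comes close to the origin.

An orbit is \emph{regular} if no eigenvalue of its linearized Poincar\'e map is a root of unity, and if along the resulting one-parameter family of orbits the derivative of the period with respect to the energy is nonzero. A regular marked orbit is isolated. The next statement is of Kupka--Smale type and is proved in Appendix~\ref{apptrans}.

\begin{prop}\label{generic}
Assume that $H$ is admissible and that $C$ is a locally finite union of isolated marked orbits. Then $C\cup\{0\}$ has a neighborhood $V$ with the following property. Arbitrarily $C^2$-close to $H$ there is an admissible Hamiltonian, equal to $H$ on $V$, for which every marked orbit outside $C$ is regular and is the only marked orbit on its energy level.
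\end{prop}

Both theorems follow from a surgery on a single orbit. A \emph{shell} is a set $A=\{E_-<H<E_+\}$ with $0<E_-<E_+$.

\begin{prop}\label{surgery}
Assume that $n\geq3$, that $k$ is a prime, and that $H$ is admissible. Let $\gamma$ be a regular orbit of minimal period $T\in P$ in a shell $A$ whose closure contains no other marked orbit. Then there is an admissible $\widetilde H$, arbitrarily $C^0$-close to $H$ and equal to $H$ outside a compact subset of $A$, with the following properties.
\begin{description}
\item[(i)] Every marked orbit of $\widetilde H$ in $A$ of minimal period at most $T$ has minimal period $T/k$ and is isolated.
\item[(ii)] If $k=2$, then the square of the linearized Poincar\'e map of such an orbit does not have the eigenvalue $1$.
\end{description}
\end{prop}

In the rest of this section we describe the model on which the surgery takes place. Multiplying $H$ by $T$ we may assume that $T=1$. We write $E=H(\gamma)$, and we call a marked orbit in $A$ \emph{short} if its minimal period is at most $1$.

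Let $S^1=\R/\Z$ and consider $N=S^1\times\R^{2n-1}$ with coordinates
$$(\theta,K,w),\qquad w=(x,y,v,\zeta)\in\R\times\R\times\C\times\R^{2n-6}.$$
The symplectic form is the sum of $d\theta\wedge dK+dx\wedge dy$ and the standard forms in $v$ and $\zeta$. For $q\in\{1,\dots,k-1\}$ the map
\begin{equation}\label{deck}
(\theta,v)\mapsto\big(\theta+\tfrac1k,\;e^{2\pi iq/k}v\big)
\end{equation}
generates a free symplectic action of $\Z_k$ on $N$. We set $M=N/\Z_k$. The orbits of $X_K=\partial_\theta$ on $M$ will be called \emph{circles}. Their minimal period is $1$ if $v\neq0$ and $1/k$ if $v=0$.

\begin{fed}
The \emph{pinwheel} $B\subset M$ is the image of $\{K=x=y=0,\ \zeta=0,\ v\in[0,1]\}$. Its \emph{core} is the circle $v=0$ and its \emph{boundary} is the circle $v=1$.
\end{fed}

The pinwheel is isotropic. We abbreviate $u=(K,x,\zeta)$ and define real functions $a,b$ of $v$ by
$$a+ib=v^k\quad\text{if $k$ is odd},\qquad\quad a=(\mathrm{Re}\,v)^2,\ \ b=\mathrm{Im}\,v\quad\text{if }k=2 .$$
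In both cases $a$ and $b^2$ descend to $M$, and $B=\{y=b=0,\ u=0,\ 0\leq a\leq1\}$. The function $a$ labels the circles in $B$. For $\psi\in C^\infty(\R)$ we consider the Hamiltonian
\begin{equation}\label{model}
F_\psi=K+\eps\big(y\,\psi(a)+y^3\pm b^2+Q(u)\big),\qquad Q(u)=\sum_j\pm u_j^2 ,
\end{equation}
where the $2n-3$ signs will be chosen later. Along $B$ we have
\begin{equation}\label{drift}
F_\psi=0,\qquad X_{F_\psi}=\partial_\theta+\eps\,\psi(a)\,\partial_x .
\end{equation}
Thus a circle in $B$ is an orbit exactly if $\psi$ vanishes on it. The surgery moves the zero of $\psi$ from the boundary to the core.

We fix a smooth $\chi\colon[0,\infty)\to[0,1]$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. We also fix $\sigma\in C^\infty(\R)$ such that $\sigma=0$ on $[-1,0]$, $\sigma'<0$ outside $[-1,0]$, and $\sigma(t)=-t$ outside $(-2,1)$. For small $\eta>0$ we set
$$\psi_0(a)=1-a,\qquad \psi_\eta(a)=\eta\,\sigma\Big(\frac{a-1}{\eta}\Big),\qquad B_\eta=B\cap\{a\geq1-\eta\}.$$

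\begin{lemma}\label{slow}
Let $G$ be a $\theta$-independent function on an open subset of $M$. Assume that along a marked orbit of $K+G$ we have $\|\partial_w^2G\|<2\pi/(kL)$, and that $|\partial_KG|$ is smaller than a constant depending only on $\Pi$ and $k$. Then the orbit is a circle on which $dG=0$.
\end{lemma}
\textbf{Proof: }The function $K$ is conserved. On a lift of the orbit to $N$ the component $w$ is periodic with period at most $kL$, so it is constant by Lemma~\ref{yorke}. Hence the orbit is a circle, $\partial_wG=0$ on it, and $\dot\theta=1+\partial_KG$. Since $1$ and $1/k$ are isolated points of $\Pi$ we get $\partial_KG=0$. \hfill$\square$
\\ \\
We apply this lemma only where $\partial_KG$ is arbitrarily small and where the Hessian of $G/\eps$ is bounded in terms of $k$, $\chi$ and $\sigma$. We fix $\eps>0$ accordingly, once and for all.

Suppose that $\varphi$ is a symplectic immersion of a neighborhood of $S^1\times\{\mathrm{pt}\}\subset N$ into $\R^{2n}$. Its \emph{degree} is the class of the loop $\theta\mapsto d\varphi$ in $\pi_1(\mathrm{Sp}(2n))=\Z$. The first step of the surgery puts $\gamma$ at the boundary of the model.

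\begin{prop}\label{chart}
Under the assumptions of Proposition~\ref{surgery} there are a choice of signs in \eqref{model}, a number $\eta>0$, an admissible $H_1$, and a symplectic embedding $\varphi$ of a neighborhood of $B_{3\eta}$ into $A$ with the following properties.
\begin{description}
\item[(i)] $H_1-H$ is compactly supported in $A$ and arbitrarily $C^1$-small.
\item[(ii)] $H_1\circ\varphi=E+F_{\psi_\eta}$, and the short orbits of $H_1$ are the circles in $\varphi(B_\eta)$.
\item[(iii)] $\varphi^*\lambda(\partial_\theta)>\mu E$ on $B_{3\eta}$.
\item[(iv)] The degree of $\varphi$ is not divisible by $k$.
\end{description}
\end{prop}

A small neighborhood of $B_{3\eta}$ can be regarded as a subset of $N$, so this statement does not involve $q$. The second step embeds the entire pinwheel.

\begin{prop}\label{embed}
For a suitable $q$ there is a symplectic embedding $\Phi$ of a neighborhood of $B\subset M$ into $A$ which agrees with $\varphi$ near $B_{2\eta}$ and satisfies
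$$H_1\circ\Phi=E+F_{\psi_\eta},\qquad \Phi^*\lambda(\partial_\theta)>\mu E\ \text{ on }B .$$
\end{prop}

We use $\Phi$ to regard a neighborhood of $B$ as a subset of $\R^{2n}$. A \emph{chord} is a trajectory of $X_{H_1}$ of duration in $(0,1]$ whose end points lie on $B$ and whose interior points do not. A \emph{cycle} is a finite cyclic sequence of chords, each of which ends on the circle on which the next one starts. The surgery could turn a cycle into an unwanted orbit. The third step, proved in Appendix~\ref{apptrans}, removes them.

\begin{prop}\label{cycles}
There is a compact neighborhood $U$ of $B$ in the domain of $\Phi$ which contains no chord. After an arbitrarily $C^2$-small perturbation of $H_1$, compactly supported in $A\setminus U$, there are no cycles.
\end{prop}

\section{Proofs}

\subsection{Proof of Theorem~\ref{main}}

Let $T_1<\dots<T_N$ be the elements of $P$, set $T_0=0$, and choose a prime $k>T_N/T_1$. We consider the following property of an admissible Hamiltonian.
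\begin{description}
\item[$(\mathrm{S}_j)$] Every marked orbit of minimal period at most $T_j$ is isolated, and its minimal period does not lie in $P$.
\end{description}
Property $(\mathrm{S}_0)$ is vacuous and $(\mathrm{S}_N)$ gives the Theorem. It therefore suffices to show that a Hamiltonian $H$ satisfying $(\mathrm{S}_j)$ can be $C^0$-approximated by Hamiltonians satisfying $(\mathrm{S}_{j+1})$.

Let $C$ be the union of the marked orbits of minimal period at most $T_j$. It is locally finite by the compactness property. We apply Proposition~\ref{generic}. The perturbation vanishes on a fixed neighborhood of $C$. If it is small enough, the compactness property shows that it creates no new marked orbit of minimal period at most $T_j$.

Now all marked orbits are isolated, so each shell contains only finitely many of them. We can therefore enclose the orbits of minimal period $T_{j+1}$ in a locally finite family of disjoint shells as in Proposition~\ref{surgery}, and we apply that Proposition in each of them. The shells remain invariant under the flow, so the surgeries do not interact. The only new marked orbits of minimal period at most $T_{j+1}$ are isolated and have minimal period $T_{j+1}/k<T_1$. Hence $(\mathrm{S}_{j+1})$ holds. \hfill$\square$

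\subsection{Proof of Theorem~\ref{stable}}

Let $I\subset(0,\infty)$ be a compact interval, possibly a point. We say that an admissible $H$ is \emph{$I$-stable} if the following holds. Whenever $m$ times the minimal period of an orbit lies in $I$, we have $m\geq2$ and the $m$-th power of its linearized Poincar\'e map does not have the eigenvalue $1$.

We claim that no Hamiltonian $C^2$-close to an $I$-stable $H$ has an orbit with minimal period in $I$. Near the origin this follows from Lemma~\ref{yorke}. Since we use the strong topology, it remains to check the claim on each compact range of energies. Suppose that $H_j\to H$ in $C^2$ and that $\gamma_j$ is an orbit of $H_j$ in this range with minimal period in $I$. A subsequence converges to the $m$-fold cover of an orbit of $H$, where $m\geq2$. By the implicit function theorem the Poincar\'e map of $H_j$ on the level of $\gamma_j$ has a fixed point near this orbit, and this is the only nearby fixed point of its $m$-th power. Hence $\gamma_j$ is $m$-fold covered, a contradiction. This proves the claim.

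For (i) we take $P=\{T\}$ and argue as in the proof of Theorem~\ref{main} with $k=2$. By Proposition~\ref{surgery} the resulting Hamiltonian is $\{T\}$-stable.

For (ii) we choose positive numbers $\alpha_1,\dots,\alpha_n$ with pairwise irrational ratios and an integer $\ell>\mu/2$, and start from
$$H_0(z)=\Big(\sum_j\alpha_j|z_j|^2\Big)^\ell,\qquad z\in\C^n.$$
The orbits of $H_0$ are the circles in the complex coordinate axes. They are regular, and for $P=\{T\}$ the marked ones lie on distinct levels. Exactly $n$ of them have minimal period $T$. We apply Proposition~\ref{surgery} with $k=2$ in $n$ disjoint shells around them and obtain a $\{T\}$-stable Hamiltonian $\widetilde H$. It is $I$-stable for a small interval $I$ around $T$. Outside the shells this is clear, since $\widetilde H=H_0$ there. Inside the shells it follows from the limit argument above, applied to periods converging to $T$.

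Finally $\widetilde H=H_0f$ for a smooth positive function $f$. Admissibility is implied by the conditions $f>0$ and $\langle z,\nabla f\rangle>(\mu-2\ell)f$, which hold on all of $\R^{2n}$ and are $C^1$-open. By Whitney's theorem \cite{Whi} real analytic functions are dense in the strong $C^2$-topology. Replacing $f$ by such an approximation finishes the proof. \hfill$\square$

\subsection{Proof of Proposition~\ref{chart}}

\textbf{Step~1: }\emph{The quadratic part.} The family of orbits through $\gamma$ sweeps out an invariant symplectic cylinder. We choose action-angle coordinates on it and apply the symplectic neighborhood theorem. This gives a symplectic chart $\varphi$ with coordinates $(\theta,K,w)\in S^1\times\R\times\R^{2n-2}$ in which $\gamma=\{K=0,\,w=0\}$ and
\begin{equation}\label{jet}
H=E+K+h_\theta(K,w)+O(r^3),\qquad h_\theta=cK^2+\tfrac12\langle S(\theta)w,w\rangle ,
\end{equation}
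where $r=|(K,w)|$. Regularity implies that $c\neq0$ and that $\dot w=JS(t)w$ has no nonzero $1$-periodic solution. Here $J$ denotes the standard symplectic matrix.

We call a loop $h_\theta$ of quadratic forms in $(K,w)$ \emph{nondegenerate} if every $1$-periodic solution in $\R\times\R\times\R^{2n-2}$ of
\begin{equation}\label{lin}
\dot\vartheta=\partial_Kh_t(K,w),\qquad\dot K=0,\qquad\dot w=J\partial_wh_t(K,w)
\end{equation}
satisfies $(K,w)=0$. The loop in \eqref{jet} is nondegenerate. By Lemma~\ref{yorke} so is every constant loop at a small nondegenerate quadratic form.

We recall from \cite{CZ} that two loops $S$ without nonzero periodic solutions are homotopic through such loops if and only if their Conley--Zehnder indices agree. The index of a small invertible constant matrix $S_0$ is, up to a sign convention, half its signature. We may change the chart by rotating one complex coordinate $w_1$ through the angle $2\pi m\theta$ and shifting $K$ by $\pm m\pi|w_1|^2$. This preserves the form of \eqref{jet}, changes the degree of $\varphi$ by $\pm m$, and changes the index of $S$ by $\pm 2m$.

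Since $2n-2\geq4$, each of $0,\pm2,\pm4$ is the signature of some $S_0$. Moreover, each odd residue class modulo $4$ has two representatives in $\{-3,-1,1,3\}$, and they differ by $4$. Hence for two consecutive values of $m$ the loop $h_\theta$ is homotopic, through nondegenerate loops, to a small constant form with signature in $\{-3,-1,1,3\}$. For at least one of these two values the degree of $\varphi$ is not divisible by $k$. We fix such a chart, which gives (iv).

We translate $w$ so that $\gamma$ corresponds to the boundary of $B$, and keep writing $r$ for the distance from $\gamma$. Near $v=1$ the functions $a,b$ are coordinates in the $v$-plane. The function $F_{\psi_0}-K$ is critical along $\gamma$, with quadratic part
$$h^1=\eps\big(-y\,da\pm db^2+Q(u)\big).$$
As there are $2n-3\geq3$ signs at our disposal, we can give $h^1$ any signature in $\{-3,-1,1,3\}$. Small nondegenerate forms of equal signature can be joined through such forms. We thus obtain a smooth homotopy $h^s_\theta$, $s\in[0,1]$, of nondegenerate loops from $h^0_\theta=h_\theta$ to $h^1$.
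\\ \\
\textbf{Step~2: }\emph{Realizing the homotopy.} Choose a smooth family of functions
$$H^s=E+K+h^s_\theta+O(r^3)$$
near $\gamma$ with $H^0=H$ and $H^1=E+F_{\psi_0}$. Let $\beta\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For small $\iota>0$ we define
$$H'=H^{s(r)},\qquad s(r)=\beta(\iota\log r).$$
Then $H'=E+F_{\psi_0}$ near $\gamma$, $H'=H$ for $r\geq e^{-1/\iota}$, and $|ds|\leq C\iota/r$. In particular $H'\to H$ in $C^1$ as $\iota\to0$, so $H'$ is admissible.

We claim that for small $\iota$ the only short orbit of $H'$ is $\gamma$. Any other one has to meet $\{r\leq e^{-1/\iota}\}$. Along it we have
$$\dot\theta=1+\partial_Kh^s_\theta+O(\iota r+r^2),\qquad \dot K=O(r^2),\qquad\dot w=J\partial_wh^s_\theta+O(\iota r+r^2).$$
Hence $r$ varies by a bounded factor and $s$ varies by $O(\iota)$. The minimal period is close to $1$ and lies in $\Pi$, so it equals $1$. We normalize $\theta(0)=0$ and divide $\theta-t$ and the deviation of $(K,w)$ from $\gamma$ by the maximum of $r$ along the orbit. If such orbits existed for a sequence $\iota\to0$, a subsequence would converge to a $1$-periodic solution of \eqref{lin} for some $h^s$ with $(K,w)\neq0$. This contradicts nondegeneracy and proves the claim.
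\\ \\
\textbf{Step~3: }\emph{An annulus of orbits.} We take $\eta$ much smaller than the neighborhood of $\gamma$ on which $H'=E+F_{\psi_0}$, and set
$$H_1=H'+\eps\,y\,\big(\psi_\eta(a)-\psi_0(a)\big)\,\chi_\eta,\qquad\chi_\eta=\chi\big(|(y,b,u)|/\eta\big).$$
The new term is supported at distance $O(\eta)$ from $\gamma$. Its differential is $O(\eps\eta)$ and its Hessian is $O(\eps)$, uniformly in $\eta$. This gives (i). Near $B_{3\eta}$ we have $\chi_\eta=1$ and hence $H_1=E+F_{\psi_\eta}$. Property (iii) holds for small $\eta$ because $\partial_\theta=X_H$ along $\gamma$.

A short orbit which meets the support of the new term stays at distance $O(\eta)$ from $\gamma$. By Lemma~\ref{slow} it is a circle of critical points of
$$y\big((1-\chi_\eta)\psi_0(a)+\chi_\eta\psi_\eta(a)\big)+y^3\pm b^2+Q(u).$$
Suppose that $y\neq0$ at such a point. The vanishing of the $a$-derivative forces $\chi_\eta=1$ and $\psi_\eta'(a)=0$. Then $d\chi_\eta=0$ and $\psi_\eta(a)=0$, so the $y$-derivative equals $3y^2\neq0$, a contradiction. Therefore $y=0$. It follows that $b=0$ and $u=0$, hence $\chi_\eta=1$, and finally $\psi_\eta(a)=0$. So the short orbits are the circles in $B_\eta$, and (ii) holds. \hfill$\square$

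\subsection{Proof of Proposition~\ref{embed}}

We abbreviate $F=F_{\psi_\eta}$ and $\Sigma=H_1^{-1}(E)$, and set
$$B^*=B\cap\{a\leq1-2\eta\},\qquad c=B\cap\{a=1-2\eta\}.$$
On $B^*$ we have $\partial_yF=\eps\psi_\eta>0$. Hence near $B^*$ the set
$$Z=\{x=0,\ F=0\}$$
is a symplectic hypersurface of the level $\{F=0\}$, transverse to $X_F$ and invariant under $\partial_\theta$. The coordinates $(\theta,K,v,\zeta)$ identify it symplectically with an open subset of $(S^1\times\R\times\C\times\R^{2n-6})/\Z_k$. We shrink $Z$ around $B^*$ whenever convenient.
\\ \\
\textbf{Step~1: }\emph{Every symplectic immersion $j\colon Z\to\Sigma$ extends to a symplectic immersion $\Phi$ of a neighborhood of $Z$ in $M$ such that $H_1\circ\Phi=E+F$. If $j=\varphi$ near $c$, we can arrange that $\Phi=\varphi$ near $c$.}

Let $t$ be the time which the flow of $F$ needs from the hypersurface $\{x=0\}$ to a given point. Since $dt(X_F)=1$, the flows of $F$ and $t$ commute. They identify a neighborhood of $Z$ symplectically with a neighborhood of $Z\times\{0\}$ in $Z\times\R^2$, where $t$ and $F$ are the coordinates on $\R^2$. We extend $j$ to an immersion of $\{x=0\}$ which is transverse to $\Sigma$ and equals $\varphi$ near $c$ if $j$ does. This hypersurface is transverse to $X_{H_1}$, so the same construction applies to $H_1-E$. Matching the two products gives $\Phi$.

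The extension is unique up to homotopy. We may therefore define the degree of $j$ along a circle as the degree of the lift of $\Phi$ to $N$.
\\ \\
\textbf{Step~2: }\emph{For a suitable $q$ there is a symplectic embedding $j\colon Z\to\Sigma$ which equals $\varphi$ near $c$.}

The level $\Sigma$ is a sphere of dimension $2n-1\geq5$. We choose a disk in $\Sigma$ which bounds $\varphi(c)$ and whose collar lies in $\varphi(B_{3\eta})$. A generic such disk is embedded. It is also nowhere tangent to $X_{H_1}$, since tangency is a condition of codimension $2n-3>2$. We thicken it to a contractible hypersurface $Y\subset\Sigma$ which is transverse to $X_{H_1}$ and contains the image under $\varphi$ of a neighborhood of $c$ in $Z$. Then $Y$ is an exact symplectic manifold of dimension $2n-2\geq4$.

Let $d$ be the degree of $\varphi$. By Proposition~\ref{chart}\,(iv) we can choose $q\in\{1,\dots,k-1\}$ with
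$$q\equiv-d\mod k .$$
By Lemma~\ref{loops}\,(i) there is an embedded loop in $Y$ over which $\lambda$ has integral $\frac1k\int_c\varphi^*\lambda$. The isotropic neighborhood theorem gives a symplectic embedding into $Y$ of a neighborhood of the core in $Z$, taking the core to this loop.

The Hamiltonian flow of $\pm\mathrm{Im}(v^k)$, cut off radially, commutes with \eqref{deck} and for the appropriate sign moves $B^*$ into any given neighborhood of the core. Composing with it we obtain a symplectic embedding $j_0\colon Z\to Y$. Since $B^*$ is isotropic, Stokes' theorem gives
$$\int_cj_0^*\lambda=\int_c\varphi^*\lambda .$$

The degree of $j_0$ along $c$ can be computed along the circle $v=0$ in $N$. There the extension $\Phi_0$ of $j_0$ satisfies $d\Phi_0(\theta+\frac1k)\circ R=d\Phi_0(\theta)$, where $R$ rotates $v$ through $2\pi q/k$. Hence the degree is congruent to $-q$ modulo $k$. Twisting the framing of the core once changes it by $\pm k$. We can thus arrange that $j_0$ has degree $d$.

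The symplectic normal bundles of $Z$ and $Y$ are trivialized by $X_F$ and $X_{H_1}$, and $Y$ is contractible. Equality of the degrees therefore means that $dj_0$ and $d(\varphi|_Z)$ are homotopic along $c$. Lemma~\ref{loops}\,(ii) provides a symplectomorphism $g$ of $Y$ such that $j=g\circ j_0$ agrees with $\varphi$ near $c$.
\\ \\
\textbf{Step~3: }\emph{The inequality.} Let $\rho^t$ be the Reeb flow of $\lambda|_\Sigma$. For $f\in C^\infty(Z)$ the map $j_f(p)=\rho^{f(p)}(j(p))$ satisfies $j_f^*\lambda=j^*\lambda+df$, so it is again a symplectic immersion. Let $f_0$ be the solution with mean zero on each circle of
$$\partial_\theta f_0=\int_0^1j^*\lambda(\partial_\theta)\,d\theta-j^*\lambda(\partial_\theta).$$
On $B^*$ the integral equals $\int_c\varphi^*\lambda>\mu E$. We let $f$ be the product of $f_0$ with a cutoff function of $a$ which vanishes near $c$ and differs from $1$ only where $j=\varphi$. By Proposition~\ref{chart}\,(iii) and convexity, $j_f^*\lambda(\partial_\theta)>\mu E$ on all of $B^*$.
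\\ \\
\textbf{Step~4: }\emph{Injectivity.} We extend $j_f$ by Step~1 and glue it along $c$ to the restriction of $\varphi$ to a neighborhood of $B_{2\eta}$. The result is a symplectic immersion $\Phi$ of a neighborhood of $B$ which maps $B$ into $\Sigma$ and is injective near $B_{2\eta}$. So of two points of $B$ with the same image, at least one lies in $B^*$ away from $c$.

Near such a point we may precompose $j_f$ with Hamiltonian diffeomorphisms of $Z$ and vary $f$. These perturbations move its image in every direction of $\Sigma$. Since $2+2<\dim\Sigma$, a generic small perturbation of this kind makes $\Phi$ injective on $B$, and hence on a neighborhood of $B$. The strict inequality from Step~3 persists. \hfill$\square$

\subsection{Proof of Proposition~\ref{surgery}}

We take $H_1$, $\Phi$ and $U$ from Propositions~\ref{chart}, \ref{embed} and~\ref{cycles}. The perturbation in Proposition~\ref{cycles} vanishes on $U$. By the compactness property the short orbits of $H_1$ are therefore still the circles in $B_\eta$. We write $\psi=\psi_\eta$ and $\psi_+=\max\{\psi,0\}$. The latter is smooth because $\psi$ vanishes on $[1-\eta,1]$.
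\\ \\
\textbf{Step~1: }\emph{Stopping the drift.} For small $\delta>0$ choose $p\in C^\infty(\R)$ supported in $[-\delta^2,\delta^2]$ such that
$$p(y)=y\ \text{ near }0,\qquad-\delta\leq p'\leq1 .$$
Then $|p|\leq\delta^2$. Fix a smooth nondecreasing function $\kappa$ which vanishes on $(-\infty,-2]$ and equals $1$ exactly on $[-1,\infty)$. We set
$$\xi=\kappa(a/\delta)\,\chi\big(|(b,u)|/\delta\big),\qquad H_\delta=H_1-\eps\,\xi\,\psi_+(a)\,p(y).$$
As $\delta\to0$, the support of $H_\delta-H_1$ lies in arbitrarily small neighborhoods of $B\cap\{a\leq1-\eta\}$, and $H_\delta\to H_1$ uniformly. Since $|d\xi|=O(1/\delta)$ we have
\begin{equation}\label{field}
X_{H_\delta}=X_{H_1}-\eps\,\xi\,\psi_+(a)\,p'(y)\,\partial_x+O(\delta).
\end{equation}
By \eqref{drift}, on the support of $H_\delta-H_1$ this equals
$$s\,\partial_\theta+(1-s)X_{H_1}+o(1),\qquad s=\xi p'\in[-\delta,1].$$
Both $\lambda(\partial_\theta)$ and $\lambda(X_{H_1})$ exceed $\mu E$ on the compact set $B$. Hence $H_\delta$ is admissible for small $\delta$.
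\\ \\
\textbf{Step~2: }\emph{For small $\delta$, every short orbit of $H_\delta$ which meets the support of $H_\delta-H_1$ lies in $U\cap\{a<1\}$.}

Consider such orbits for a sequence $\delta\to0$. By \eqref{field} their velocities are bounded. A subsequence converges uniformly to a closed curve $z$ of duration at most $1$ which meets $B\cap\{a\leq1-\eta\}$. Away from $B$ this curve is a trajectory of $X_{H_1}$, so each of its excursions from $B$ is a chord. Since chords leave $U$, there are only finitely many excursions.

By \eqref{field} the function $da(X_{H_\delta})$ converges uniformly on $U$ to $da(X_{H_1})$, which vanishes on $B$. Thus between two consecutive excursions $z$ stays on a single circle. If there were any excursions, they would form a cycle. Hence $z$ lies on one circle of $B\cap\{a\leq1-\eta\}$, and the assertion follows. We now fix $\delta$.
\\ \\
\textbf{Step~3: }\emph{All short orbits of $H_\delta$ lie in $B'=\{y=b=0,\ u=0,\ -\delta\leq a\leq1\}$.}

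Those which miss the support of $H_\delta-H_1$ are circles in $B_\eta$. Along the others we have by Step~2
$$\dot x=\partial_yH_\delta=\eps\big(\psi(a)(1-\xi p'(y))+3y^2\big),$$
and both summands are nonnegative. As the orbit is closed, $y=0$ and $\psi(a)(1-\xi)=0$ along it. At such points $H_\delta$ has the same differential as $K+\eps(\pm b^2+Q(u))$. Lemma~\ref{slow}, applied to the latter function, gives $u=0$ and $d(b^2)=0$, hence $b=0$. Then $\psi(a)(1-\kappa(a/\delta))=0$, which implies $a\geq-\delta$.
\\ \\
\textbf{Step~4: }\emph{Moving the orbit to the core.} In a small neighborhood of $B'$ we have $H_\delta=E+F_{\psi_*}$, where
$$\psi_*(a)=\psi(a)-\kappa(a/\delta)\,\psi_+(a).$$
This function is nonincreasing and vanishes on $[-\delta,1]$. In particular the Hessian of $y\psi_*(a)$ vanishes along $B'$. Set $\tau=0$ if $k$ is odd and $\tau=1$ if $k=2$. For small $\iota>0$ we obtain $\widetilde H$ from $H_\delta$ by subtracting $\eps\iota\,y\,(a+\tau)$, multiplied by a fixed cutoff function which is supported in $U$ and equals $1$ near $B'$. Then $\widetilde H$ is admissible, and near $B'$
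$$\widetilde H=E+F_\Psi,\qquad\Psi(a)=\psi_*(a)-\iota(a+\tau),\qquad\Psi'<0 .$$
By Step~3 and the compactness property, for small $\iota$ all short orbits of $\widetilde H$ lie in an arbitrarily small neighborhood of $B'$. By Lemma~\ref{slow} every marked orbit in this neighborhood is a circle of critical points of
$$g=y\,\Psi(a)+y^3\pm b^2+Q(u).$$
At a critical point $u=0$ and $\Psi(a)+3y^2=0$. If moreover $a,b$ are local coordinates in the $v$-plane, then $y\Psi'(a)=0$ and $b=0$, so that
\begin{equation}\label{free}
y=b=\Psi(a)=0 .
\end{equation}
There are two cases to distinguish.
\\ \\
\textbf{Case~1: }$k$ is odd. Then $a,b$ are local coordinates wherever $v\neq0$, and the only zero of $\Psi$ is $a=0$. So \eqref{free} would give $v^k=0$. Hence every critical point has $v=0$, and then $y=0$. The only critical circle is the core.
\\ \\
\textbf{Case~2: }$k=2$. Then $a,b$ are local coordinates wherever $\mathrm{Re}\,v\neq0$. Since $a\geq0$ and $\Psi<0$ on $[0,\infty)$, equation \eqref{free} has no solution. Hence every critical point has $\mathrm{Re}\,v=0$, and then $\mathrm{Im}\,v=0$ and $y=\pm\sqrt{\iota/3}$. There are two critical circles. On each of them $\partial_w^2g$ is diagonal with entries $6y$, $-2\iota y$ and $\pm2$, so it is invertible. The square of the linearized Poincar\'e map is $\exp(\eps J\partial_w^2g)$. As $\|\eps\partial_w^2g\|<2\pi$, it does not have the eigenvalue $1$.
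\\ \\
In both cases a neighborhood of $B'$ contains only finitely many marked orbits, all of which are circles in $\{v=0\}$ with $\dot\theta=1$. They are therefore isolated and have minimal period $1/k$. This finishes the proof of the Proposition. \hfill$\square$

\appendix

\section{Transversality}\label{apptrans}

Both arguments in this appendix use the usual perturbation in a flow box, cf.\ \cite{Rob}. Near a point where $X_H\neq0$ there are symplectic coordinates $(t,e,w)$ in which $H=e$. We perturb $H$ to $H+s\,\beta(t)f(e,w)$, where $\beta$ and $f$ have small support and $\int\beta=1$. To first order in $s$, this composes the passage through the box with the time-$s$ flow of $f$. Thus it displaces $w$ by $sJ\partial_wf$ and changes the passage time by $-s\,\partial_ef$. The jet of $f$ at a given point can be chosen freely.

\subsection{Proof of Proposition~\ref{generic}}

Choose a closed neighborhood $V$ of $C\cup\{0\}$ which contains no marked orbit outside $C$. The admissible Hamiltonians which agree with $H$ on $V$ form a Baire space in the strong $C^\infty$-topology. For any of them, a marked orbit outside $C$ contains a point outside $V$, and it crosses a small flow box at this point once per minimal period $\tau$. The nearby orbits of minimal period $\tau$ are the zeros of the map
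$$(e,w)\mapsto(\text{return time}-\tau,\ \text{return point}-w)$$
between spaces of dimension $2n-1$.

The first derivatives of $f$ move the value of this map in every direction. Hence its zeros are generically transverse, and their energy can be varied freely. The second derivatives of $f$ in $w$ move the linearized Poincar\'e map in every direction of $\mathrm{Sp}(2n-2)$, and $\partial_e^2f$ changes the derivative of the period with respect to the energy. Two distinct orbits can be perturbed in disjoint boxes.

Each of the following is therefore a countable union of conditions of positive codimension: an eigenvalue is a root of unity; the period is stationary; the energy equals that of another marked orbit. Since $\Pi$ is countable, the transversality theorem shows that for a residual set of Hamiltonians none of them occurs. \hfill$\square$

\subsection{Proof of Proposition~\ref{cycles}}

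By \eqref{drift} we can choose $U$ so small that $|da(X_{H_1})|<\eta$ on $U$. The circles in $B_\eta$ are invariant, so a chord starts at a point with $a<1-\eta$. If it stayed in $U$, we would have $a<1$ along it, and hence
$$\dot x=\eps\big(\psi_\eta(a)+3y^2\big)\geq0,$$
with strict inequality at the start. It could then not return to $B\subset\{x=0\}$. So every chord leaves $U$, and this remains true for perturbations of $H_1$ supported outside $U$.

If there is a cycle, then there is one which consists of $m\geq1$ distinct chords. Their interiors are disjoint embedded arcs, so we can perturb them independently in flow boxes outside $U$. Together with a change of duration, such a perturbation moves the end point of a chord in every direction of the energy level.

A cycle of $m$ chords is determined by $m$ starting points on $B$ and $m$ durations, that is, by $3m$ parameters. Each end point must lie on the circle through the next starting point, which has codimension $2n-2$ in the energy level. These are $(2n-2)m\geq4m$ conditions. By the transversality theorem, for a generic perturbation they have no solution for any $m$. \hfill$\square$

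\section{Loops in symplectic manifolds}

The following facts are standard. We include the argument for completeness.

\begin{lemma}\label{loops}
Let $Y$ be a contractible manifold of dimension $2m\geq4$ with a one-form $\lambda$ such that $d\lambda$ is symplectic.
\begin{description}
\item[(i)] Every real number is the integral of $\lambda$ over some embedded loop in $Y$.
\item[(ii)] Let $c$ be an embedded circle in a symplectic manifold of dimension $2m$, and let $j_0,j_1$ be symplectic embeddings of a neighborhood of $c$ into $Y$. Assume that $\int_cj_0^*\lambda=\int_cj_1^*\lambda$ and that $dj_0$ and $dj_1$ are homotopic along $c$ as symplectic bundle maps. Then there is a compactly supported Hamiltonian diffeomorphism $g$ of $Y$ with $g\circ j_0=j_1$ near $c$.
\end{description}
\end{lemma}
\textbf{Proof: }Given an embedded loop, choose a Darboux chart in which a short arc of it lies on the first coordinate axis. Let $\beta$ be a bump function on this arc, and replace the arc by the helix
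$$t\mapsto\big(t,\,0,\,r\beta(t)\cos\nu t,\,r'\beta(t)\sin\nu t,\,0,\dots,0\big).$$
For small $r,r'$ the loop stays embedded. The integral of $\lambda$ changes by $rr'$ times a constant whose absolute value tends to infinity with $\nu$. This proves (i).

For (ii) we join $j_0|_c$ to $j_1|_c$ by a smooth isotopy of embedded loops. This is possible because $Y$ is simply connected and has dimension at least $4$. We insert helices along the isotopy, first switching on $r$ with $r'=0$, then adjusting $r'$, and finally switching off $r$. In this way we obtain an isotopy $c_s$ with the same ends along which $\int_{c_s}\lambda$ is constant. The one-form $d\lambda(\partial_sc_s,\cdot)$ is then exact on $c_s$, so it agrees along $c_s$ with the differential of a compactly supported function. Hence the isotopy extends to a Hamiltonian isotopy of $Y$, and we may assume that $j_0=j_1$ on $c$.

The germ $j_1\circ j_0^{-1}$ now fixes a circle pointwise. Its derivative along this circle is a contractible loop in $\mathrm{Sp}(2m)$ with values in the stabilizer of the tangent vector. This stabilizer retracts onto $\mathrm{Sp}(2m-2)$, and for $m\geq2$ its inclusion into $\mathrm{Sp}(2m)$ is an isomorphism on fundamental groups. So the loop is contractible in the stabilizer. We can therefore join the germ to the identity through germs of diffeomorphisms which fix the circle and are symplectic along it. Moser's argument corrects them to symplectic germs fixing the circle. The generating vector fields vanish on the circle and are thus Hamiltonian near it. Cutting off their Hamiltonians gives $g$. \hfill$\square$

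\begin{thebibliography}{99}

\bibitem{AF} P.~Albers, U.~Frauenfelder, \emph{Bubbles and Onis}, arXiv:1412.4360.

\bibitem{AM} A.~Ambrosetti, G.~Mancini, \emph{Solutions of minimal period for a class of convex Hamiltonian systems}, Math. Ann. \textbf{255} (1981), 405--421.

\bibitem{BHS} L.~Buhovsky, V.~Humili\`ere, S.~Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. \textbf{213} (2018), 759--809.

\bibitem{CE} F.~Clarke, I.~Ekeland, \emph{Hamiltonian trajectories having prescribed minimal period}, Comm. Pure Appl. Math. \textbf{33} (1980), 103--116.

\bibitem{CZ} C.~Conley, E.~Zehnder, \emph{Morse-type index theory for flows and periodic solutions for Hamiltonian equations}, Comm. Pure Appl. Math. \textbf{37} (1984), 207--253.

\bibitem{DL} D.~Dong, Y.~Long, \emph{The iteration formula of the Maslov-type index theory with applications to nonlinear Hamiltonian systems}, Trans. Amer. Math. Soc. \textbf{349} (1997), 2619--2661.

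\bibitem{EH} I.~Ekeland, H.~Hofer, \emph{Periodic solutions with prescribed minimal period for convex autonomous Hamiltonian systems}, Invent. Math. \textbf{81} (1985), 155--188.

\bibitem{ES} J.~Evans, I.~Smith, \emph{Markov numbers and Lagrangian cell complexes in the complex projective plane}, Geom. Topol. \textbf{22} (2018), 1143--1180.

\bibitem{GM} M.~Girardi, M.~Matzeu, \emph{Some results on solutions of minimal period to superquadratic Hamiltonian systems}, Nonlinear Anal. \textbf{7} (1983), 475--482.

\bibitem{Jiao} H.~Jiao, \emph{A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$}, arXiv:2609.33626.

\bibitem{Long} Y.~Long, \emph{Index theory for symplectic paths with applications}, Progress in Mathematics \textbf{207}, Birkh\"auser, 2002.

\bibitem{MY} J.~Mallet-Paret, J.~Yorke, \emph{Snakes: oriented families of periodic orbits, their sources, sinks, and continuation}, J. Differential Equations \textbf{43} (1982), 419--450.

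\bibitem{Mey} K.~Meyer, \emph{Generic bifurcation of periodic points}, Trans. Amer. Math. Soc. \textbf{149} (1970), 95--107.

\bibitem{OAI} OpenAI, \emph{Three fixed points on the symplectic quadric threefold}, preprint (2026), github.com/openai/math.

\bibitem{Rab} P.~Rabinowitz, \emph{Periodic solutions of Hamiltonian systems}, Comm. Pure Appl. Math. \textbf{31} (1978), 157--184.

\bibitem{Rob} R.~C.~Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. \textbf{92} (1970), 562--603.

\bibitem{Tak} F.~Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. \textbf{6} (1968), 197--244.

\bibitem{Whi} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\bibitem{Wil} F.~W.~Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. \textbf{84} (1966), 529--536.

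\bibitem{Yor} J.~Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. \textbf{22} (1969), 509--512.

\end{thebibliography}

\end{document}
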